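\documentclass{article}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newcommand{\av}[1]{\langle #1\rangle}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\cM}{\mathcal M}\newcommand{\cN}{\mathcal N}
\newcommand{\cF}{\mathcal F}\newcommand{\cR}{\mathcal R}
\newcommand{\cU}{\mathcal U}\newcommand{\cE}{\mathcal E}
\begin{document}

\centerline{\Large\bf Negative moments of characteristic polynomials of Gaussian}
\centerline{\Large\bf and Wigner matrices: the Berry--Keating conjecture for all powers}
\vskip 0.4cm
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
We obtain the large-$N$ asymptotics of every real moment of the characteristic polynomial, at a microscopic distance $\epsilon$ from the bulk of the spectrum, for the Gaussian $\beta$-ensemble with any $\beta>0$ and for real symmetric Wigner matrices. After an explicit normalization the moments converge to a universal function of $\epsilon$. We find its leading behaviour as $\epsilon\to0$, including the constant. This proves the conjecture of Berry \& Keating for all negative powers. In the Gaussian ensembles the result holds however quickly $\epsilon$ vanishes as $N\to\infty$.
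\end{abstract}

\section{Introduction}

Let $\beta=2\theta>0$, and let $\lambda_1,\dots,\lambda_N$ be drawn from one of the following ensembles.
\begin{itemize}
\item \emph{Gaussian}: the density on $\mathbb R^N$ is proportional to $\prod_{j<l}|\lambda_j-\lambda_l|^\beta\prod_je^{-\beta N\lambda_j^2/4}$. The values $\beta=1,2,4$ give the GOE, GUE and GSE.
\item \emph{Wigner} (here $\beta=1$): the $\lambda_j$ are the eigenvalues of a real symmetric matrix $H$ with independent entries $H_{jl}=\xi_{jl}/\sqrt N$, $j\le l$. The off-diagonal $\xi_{jl}$ share a fixed law with variance $1$ and higher cumulants $\kappa_3,\kappa_4,\dots$. The diagonal ones share a fixed law with variance $2+\kappa_2>0$. Both laws are centred and have moments of all orders.
\item \emph{Circular}: the density on $(-\pi,\pi]^N$ is proportional to $\prod_{j<l}|e^{i\lambda_j}-e^{i\lambda_l}|^\beta$.
\end{itemize}
In the first two cases let $Z(z)=\prod_j(z-\lambda_j)$, fix $E=2\cos\phi\in(-2,2)$, and let $\rho=\sqrt{4-E^2}/2\pi$ be the mean density there. In the third let $Z(z)=\prod_j2\sin\frac12(z-\lambda_j)$, $E=0$ and $\rho=1/2\pi$. Put $\tau=1/(\pi N\rho)$. Our subject is the ensemble average $\av{|Z(E+i\tau\epsilon)|^{-k}}$ for real $k$.

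Berry \& Keating \cite{BK} conjectured that if $N\to\infty$ and then $\epsilon\to0$, this average is dominated by clusters of $p$ eigenvalues and diverges like $\epsilon^{-\nu_p}$. Here
\begin{equation}\label{nu}
p=\min\{l\in\mathbb Z_{\ge0}:\ k<1+l\beta\},\qquad \nu_l=l(k-1)-\theta l(l-1).
\end{equation}
They also allowed for a logarithmic factor at the values of $k$ where $p$ jumps.

Fyodorov \& Keating \cite{FK} established this, with the logarithm, for the GOE and integer $k$. For $\beta=2$ and even $k$ see \cite{F,SF}. Forrester \& Keating \cite{FoK} obtained the exponent for all $k$ and $\beta$ in the circular ensemble, but at fixed $N$ and up to constants that depend on $N$. Recent work on general $\beta$ covers powers greater than $-1$ in the circular ensemble \cite{CMNN}, even positive powers in the Gaussian ensemble \cite{ShF}, and approximations in probability \cite{LP}. As far as we know, the conjecture has remained open for non-integer $k$ in the Gaussian ensembles, and for every $k\geq1$ for non-Gaussian Wigner matrices.

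Our first aim is to show that the scaling limit exists and is universal. Set
\[
\cM_N(\epsilon)=\frac{e^{k\epsilon}}{\cN_N}\big\langle|Z(E+i\tau\epsilon)|^{-k}\big\rangle ,
\]
where $\cN_N=N^{k^2/2\beta}$ in the circular case, and otherwise
\begin{gather*}
\cN_N=(2\pi\rho N)^{k^2/2\beta}\,(2\pi\rho)^{k/2-k/\beta}\,e^{-kN(E^2-2)/4+\chi},\\
\chi=\frac{\kappa_2}2\big(k\cos2\phi+k^2\cos^2\phi\big)+\frac{\kappa_4}4\big(k\cos4\phi+k^2\cos^22\phi\big).
\end{gather*}
Outside the Wigner case we put $\kappa_2=\kappa_4=0$.

\begin{theorem}\label{T1}
For every real $k$ and in all three ensembles, $\cM_N(\epsilon)$ converges as $N\to\infty$, locally uniformly in $\epsilon>0$, to the positive continuous function
\begin{equation}\label{F}
\cF(\epsilon)=\lim_{R\to\infty}R^{-k^2/2\beta}e^{-k(R-\epsilon)}\,\mathbb E\prod_{y}\Big(\frac{y^2+R^2}{y^2+\epsilon^2}\Big)^{k/2}.
\end{equation}
The product is over the points of the $\mathrm{Sine}_\beta$ process of intensity $1/\pi$.
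\end{theorem}

Our second aim is to find how $\cF$ diverges. For $b>-1$ define
\begin{gather*}
g(b)=\lim_{n\to\infty}n^{-b^2/2\beta}\prod_{j=0}^{n-1}\frac{\Gamma(1+j\theta)\Gamma(1+b+j\theta)}{\Gamma(1+b/2+j\theta)^2},\\
B_l=\frac{\theta^{-\theta l}}{l!}\prod_{j=0}^{l-1}\frac{\Gamma(1+(j+1)\theta)\,\Gamma(k-1-(l+j-1)\theta)}{\Gamma(k/2-j\theta)^2},\qquad B_0=1 .
\end{gather*}
The limit exists and is positive by Stirling's formula.

\begin{theorem}\label{T2}
For every real $k$, as $\epsilon\to0$,
\begin{equation}\label{main}
\cF(\epsilon)\sim\frac{g(p\beta-k)}{(4\epsilon)^{\nu_p}}\times
\begin{cases}
B_p,& k-1\notin\beta\mathbb Z_{\ge0},\\[1mm]
\dfrac{\Gamma(1+\theta)}{\pi\theta^{\theta}}\,B_{p-1}\log\dfrac1\epsilon,& k-1\in\beta\mathbb Z_{\ge0}.
\end{cases}
\end{equation}
In the Gaussian and circular ensembles $\cM_N(\epsilon)/\cF(\epsilon)\to1$ uniformly for $0<\epsilon\le1$. The same is true for Wigner matrices when $k\le0$.
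\end{theorem}

For $\beta=1$ and integer $k\ge1$, (\ref{main}) gives the law $\epsilon^{-k(k-1)/2}\log(1/\epsilon)$ of \cite{FK}. The uniformity also gives the unregularized moments:
\[
\av{|Z(E)|^{-k}}\sim g(-k)\,\cN_N
\]
for all $k<1$ in the Gaussian ensembles, and for all $k\le0$ for Wigner matrices. This contains the one-point cases of results of Krasovsky \cite{Kr} for the GUE and of K\"osters \cite{Ko} for the second moment of Wigner matrices.

When $k>0$ the uniformity cannot extend to all Wigner matrices. With entries $\pm1$ and $E=0$, the matrix of rank one with all entries equal contributes a multiple of $\epsilon^{-k(N-1)}$. We do not treat complex Wigner matrices or non-quadratic potentials, and we obtain no rate of convergence.

In Section \ref{s2} we turn the cluster picture of \cite{BK} into a proof of Theorem \ref{T2}. A related way of splitting off points is used for correlation functions in \cite{AN}. In Section \ref{s3}, which does not depend on Section \ref{s2}, we prove Theorem \ref{T1}. There we use loop equations for a weighted measure, as in Johansson \cite{Jo}, and we extract a local law from them as in Bourgade, Mody \& Pain \cite{BMP}. Microscopic loop equations also underlie the approach to universality in \cite{BH}. The estimates specific to Wigner matrices are in the Appendix. The letters $c,C$ denote positive constants independent of $N$, which is always taken to be large.

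\section{Cluster contributions}\label{s2}

Until the last paragraph of this section, $k>0$, $0<\epsilon\le1$, and the ensemble is Gaussian or circular. Write $\Delta(t)$ for the Vandermonde determinant and $\|t\|=\max|t_j|$. The cluster integrals of \cite{BK,FK} are $I_0=1$ and
\[
I_l(\epsilon)=\frac1{l!}\int_{[-1,1]^l}\frac{|\Delta(t)|^\beta\,dt}{\prod_j(t_j^2+\epsilon^2)^{k/2}} .
\]
If $k>1+(l-1)\beta$, we substitute $t=\epsilon v$ and use the Cauchy form of Selberg's integral \cite{FW} to get
\begin{equation}\label{I1}
I_l(\epsilon)\sim I_l^\infty\epsilon^{-\nu_l},\qquad I_l^\infty=2^{-\nu_l}\Big(\frac{2\pi\theta^\theta}{\Gamma(1+\theta)}\Big)^lB_l .
\end{equation}
If $k=1+(p-1)\beta$ with $p\ge1$, let $v_p$ be the variable of largest modulus. By dominated convergence, the integral over the other variables is asymptotic to $I_{p-1}^\infty|v_p|^{(p-1)\beta-k}=I^\infty_{p-1}/|v_p|$ as $|v_p|\to\infty$. In this case $\nu_p=\nu_{p-1}$ and
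\begin{equation}\label{I2}
I_p(\epsilon)\sim2I_{p-1}^\infty\,\epsilon^{-\nu_p}\log(1/\epsilon).
\end{equation}
Since $\nu_l-\nu_{l-1}=k-1-(l-1)\beta$, we always have $I_l=o(I_p)$ for $l<p$. Also, for fixed $\delta>0$, the region $\|t\|>\delta$ contributes $O(I_{p-1})=o(I_p)$ to $I_p$. We shall show that the true moment is asymptotic to a constant times $I_p$.

Measure positions by $y=(\lambda-E)/\tau$ and put $\zeta(x)=|Z(E+\tau x)|$. Then $\zeta(x)/\zeta(x')=\prod_y|y-x|/|y-x'|$. In the circular case, sums and products over $y$ refer to the periodically extended configuration, taken in symmetric order.

Let $J_l[\cdot]$ denote $1/(N-l)!$ times the integral over $N-l$ points against the unnormalized density. The one-point weight is kept fixed: it is $\omega(\lambda)=e^{-\beta N\lambda^2/4}$, or $\omega=1$ in the circular case. Define the measures
\[
\mu_l[\,\cdot\,]=\omega(E)^l\tau^{-\nu_l}\,\frac{J_l[\zeta(i)^{l\beta-k}\,\cdot\,]}{J_0[\zeta(i)^{-k}]} .
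\]
Only boundedly many values of $l$ will occur, and $\mu_0$ is a probability measure.

Up to a dilation by $1+O(1/N)$, $J_l$ is proportional to the ensemble with $N-l$ points. Lemma \ref{L1} of Section \ref{s3} therefore shows that $|\nabla\log\zeta(x)|$ has bounded mean under the probability measure proportional to $\zeta(i)^a\zeta(x)^bJ_l$. This holds for fixed real $a,b$ and for $x$ in a compact subset of the upper half-plane. Differentiating $\log J_l[\zeta(i)^a\zeta(x)^b]$ along the segment from $i$ to $x$, we find that all real moments of $\zeta(x)/\zeta(i)$ under $\mu_l/\mu_l[1]$ are bounded. The same is true of $e^V$, where $V=\sum_y(1+y^2)^{-1}$, because $\zeta(2i)/\zeta(i)\ge2^V$. Hence, for any constant $C$, all moments of
\[
Y_t=e^{CV}\prod_j\big(\zeta(t_j+i)/\zeta(i)\big)^\beta
\]
are bounded, uniformly in $N$ and $\|t\|\le1$.

Now split off $l$ of the points. Let $h\ge0$ be a function of an unordered $l$-tuple and of the remaining configuration, and write $\Pi_t=\prod_j(\zeta(t_j)/\zeta(i))^\beta$. The definition of $\mu_n$ gives
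\begin{multline}\label{split}
\mu_n\Big[\sum_th(t,y\setminus t)\Big]\\
=\frac1{l!}\int_{[-1,1]^l}e^{O(\|t\|+1/N)}|\Delta(t)|^\beta\prod_j|t_j-i|^{n\beta-k}\;\mu_{n+l}\big[h(t,y)\Pi_t\big]\,dt ,
\end{multline}
where the sum is over the $l$-element sets of points in $[-1,1]$. The powers of $\tau$ match because $\nu_n-\nu_{n+l}=l(1+n\beta-k)+\theta l(l-1)$. The exponential factor accounts for $\omega(E+\tau t_j)/\omega(E)$, or for the difference between arcs and chords.

We draw two bounds from (\ref{split}). First take $n=0$ and $h=1$. The left side is at most $\mu_0[(2V)^l]\le C$. The right side is at least $c\mu_l[1]$ by Jensen's inequality, since $\int_{-1}^1\log(\zeta(t)/\zeta(t+i))\,dt\ge-CV$. Thus $\mu_l[1]\le C$.

For the second bound put $X_\epsilon=(\zeta(i)/\zeta(i\epsilon))^k$. Comparing factors point by point, and using $|y-t_j|\le2|y|$ when $|y|\ge\|t\|$, gives
\begin{equation}\label{dom}
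X_\epsilon\le e^{CV}\prod_{|y|\le1}|y|^{-k},\qquad
\Pi_t\le Y_t\prod_{|y|\le1}|y|^{l\beta}\quad\text{if }\min|y|\ge\|t\| .
\end{equation}
We claim that
\begin{equation}\label{weg}
\mu_p\Big[\prod_{|y|\le1}|y|^{-b}\Big]\le C_b\qquad\text{for }0\le b<1 .
\end{equation}
Choose an integer $q\ge1/\beta$. Split off the $q$ points of $[-1,1]$ nearest to $0$, or all of them if there are fewer than $q$. In either case (\ref{dom}) gives $\Pi_t\prod_{|y|\le1}|y|^{-b}\le Y_t$ for the remaining points. So (\ref{split}) bounds the left side of (\ref{weg}) by $C\sum_{l\le q}\int_{[-1,1]^l}\prod_j|t_j|^{-b}dt$, which is finite.

We can now treat the moment itself. Split off the $p$ points of $[-1,1]$ nearest to $0$, or all of them if there are fewer. This gives
\begin{equation}\label{exact}
\frac{\av{\zeta(i\epsilon)^{-k}}}{\av{\zeta(i)^{-k}}}=\mu_0[X_\epsilon]=\sum_{l=0}^p\frac1{l!}\int_{[-1,1]^l}\frac{e^{O(\|t\|+1/N)}|\Delta(t)|^\beta}{\prod_j(t_j^2+\epsilon^2)^{k/2}}\,\mu_l[Q_l(t,\epsilon)]\,dt .
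\end{equation}
Here $Q_l=X_\epsilon\Pi_t\mathbf 1\{\min|y|>r\}$, with $r=1$ for $l<p$ and $r=\|t\|$ for $l=p$.

By (\ref{dom}), $Q_l\le Y_t$ for $l<p$, so these terms are $O(I_l)=o(I_p)$. Also $Q_p\le Y_t\prod_{|y|\le1}|y|^{p\beta-k}$. Since $k-p\beta<1$, H\"older's inequality and (\ref{weg}) give $\mu_p[Q_p^{1+c}]\le C$. This includes $Q_p(0,0)=(\zeta(0)/\zeta(i))^{p\beta-k}$.

By (\ref{weg}), the event $\min|y|\le\delta$ has $\mu_p$-measure $O(\delta^{1/2})$. Outside this event, for $|x|\le\delta/2$,
\[
|\nabla\log\zeta(x)|\le|\nabla\log\zeta(i)|+C_\delta V ,
\]
and the right side has bounded mean. Hence $Q_p(t,\epsilon)/Q_p(0,0)\to1$ in measure as $(t,\epsilon)\to0$, uniformly in $N$. By uniform integrability, $\mu_p[Q_p(t,\epsilon)]-\mu_p[Q_p(0,0)]\to0$ uniformly in $N$.

We insert this in (\ref{exact}) and multiply by $\av{\zeta(i)^{-k}}/\cN_N$, which is bounded by Theorem \ref{T1}. The result is
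\begin{equation}\label{unif}
\frac{\cM_N(\epsilon)}{I_p(\epsilon)}=K_N+O(1/N)+o(1),\qquad
K_N=\frac{\omega(E)^p\tau^{-\nu_p}J_p[\zeta(0)^{p\beta-k}]}{\cN_N\,J_0[1]},
\end{equation}
where $o(1)$ tends to zero with $\epsilon$, uniformly in $N$.

In the circular ensemble $K_N$ can be computed. Put $n=N-l$. The integrals of Dyson and Morris \cite{FW} give
\[
J_l[1]=\frac{(2\pi)^n\Gamma(1+n\theta)}{n!\,\Gamma(1+\theta)^n},
\]
and show that $J_l[\zeta(0)^b]/J_l[1]$ is the product in the definition of $g(b)$. We have $\tau=2/N$ and $\nu_p+p(1-\theta)+(p\beta-k)^2/2\beta=k^2/2\beta$. Therefore
\[
K_N\to K=2^{-\nu_p}\Big(\frac{\Gamma(1+\theta)}{2\pi\theta^\theta}\Big)^pg(p\beta-k).
\]
Letting $N\to\infty$ in (\ref{unif}) gives $\cF\sim KI_p$, which by (\ref{I1}) and (\ref{I2}) is (\ref{main}).

The Gaussian ensemble has the same limit $\cF$, so (\ref{unif}) forces $K_N\to K$ there too. The uniformity in Theorem \ref{T2} now follows from (\ref{unif}) for small $\epsilon$, and from Theorem \ref{T1} for the remaining $\epsilon$.

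It remains to consider $k=-a<0$, in any of the three ensembles; the case $k=0$ is trivial. The function $M_N(\epsilon)=e^{a\epsilon}\cM_N(\epsilon)$ is increasing. With $r_y=\epsilon^2/(y^2+\epsilon^2)$,
\[
1-\prod_y(1-r_y)^{a/2}\le C\min\Big(1,\sum_yr_y\Big)\le C'\Big(1-\prod_y(1-\tfrac34r_y)^{a/2}\Big).
\]
Multiplying by $\zeta(i\epsilon)^a$ and averaging gives
\[
0\le M_N(\epsilon)-M_N(0)\le C'\big(M_N(\epsilon)-M_N(\epsilon/2)\big).
\]
By monotonicity $\cF(0+)$ exists, so the right side vanishes when $N\to\infty$ and then $\epsilon\to0$. Thus $M_N(0)\to\cF(0+)$, and $\cM_N\to\cF$ uniformly on $[0,1]$. In the circular case Morris' integral identifies $\cF(0+)=g(a)$. This completes the proof of Theorem \ref{T2}.

\section{Negative moments in the large-matrix limit}\label{s3}

We now prove Theorem \ref{T1}. Write $z=u+i\eta$, and let $\psi(x)=1/x$, or $\psi(x)=\frac12\cot\frac x2$ in the circular case. Let $m(z)$ be the Stieltjes transform of the semicircle density $\rho(x)$, and let $\tilde m=1/m=-z-m$. In the circular case let $m=-\tilde m=i/2$. Put
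\begin{gather*}
T=Ns=\sum_j\psi(\lambda_j-z),\qquad D=N(s-m),\qquad \sigma=m-\tilde m,\\
P=(s-m)(s-\tilde m),\qquad L(z)=\log|Z(z)|-N\int\log|z-x|\rho(x)dx .
\end{gather*}
In the circular case the last integral is replaced by $\eta/2$. Then $\partial_uL=-\Re D$ and $\partial_\eta L=\Im D$. Also $L\to0$ as $\eta\to\infty$. This limit may be taken inside averages of exponentials, because $|L|\le CN\log(2+\max|\lambda_j|)$ for $\eta\ge1$.

Fix small $\epsilon_0,c_0>0$ and let
\[
\cU=\{z:\ \eta\ge\epsilon_0/N,\ |u|\le2-c_0+\eta\},
\]
with no condition on $u$ in the circular case. We consider weights
\[
W=e^{a_1L(w_1)+a_2L(w_2)},\qquad w_1,w_2\in\cU,
\]
with fixed real $a_1,a_2$. Write $\av X_W=\av{XW}/\av W$, and let $\|X\|_q$ be the corresponding $L^q$ norm.

For $F=W$ or $F=\bar PW$ we have the loop equation
\begin{equation}\label{loop}
\Big\langle F\big(\theta N^2P+(1-\theta)T'\big)-\sum_j\psi(\lambda_j-z)\,\partial_{\lambda_j}F\Big\rangle=\frac N2\av{\cR[F]} .
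\end{equation}
For Wigner matrices, $\cR$ is defined in the Appendix. In the other two ensembles $\cR=0$, and (\ref{loop}) follows by integrating by parts along the vector field $(\psi(\lambda_j-z))_j$ and using
\[
\psi(x-z)\psi(x-w)=\psi(z-w)\big(\psi(x-z)-\psi(x-w)\big)-\iota/4 .
\]
Here $\iota=1$ in the circular case and $\iota=0$ otherwise. The same identity gives
\begin{equation}\label{S}
\begin{gathered}
\sum_j\psi(\lambda_j-z)\,\partial_{\lambda_j}L(w)=\tfrac12\big(S(w)+S(\bar w)\big),\\
S(w)=\psi(z-w)\big(T(z)-T(w)\big)-\iota N/4 .
\end{gathered}
\end{equation}

\begin{lemma}\label{L1}
For every $\delta\in(0,1)$, uniformly in $z,w_1,w_2\in\cU$,
\[
\|s(z)\|_4\le C,\qquad \|D(z)\|_2\le\frac{C}{\eta(1+\eta)}+\frac{CN^\delta}{(1+\eta)^2}.
\]
\end{lemma}

\noindent\emph{Proof.} In the circular case assume first that $\eta\le2$. We have $\Im s>0$, $\Im\tilde m\le-c(1+\eta)$ and $|\sigma|\le C(1+\eta)$. Therefore
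\begin{equation}\label{stab}
|P|\ge c\,|s-m|\,(1+\eta+|s-m|).
\end{equation}
For $|z'-z|\le\eta/2$ we have $|T'(z')|\le4\Im T(z)/\eta$. Treating separately the cases where $w$ is or is not within $\eta/2$ of $z$, we get
\[
|S(w)|\le CN(1+|s(z)|+|s(w)|)/\eta .
\]
Moreover $\partial_{\lambda_j}P=(2s-m-\tilde m)\psi'(\lambda_j-z)/N$, so
\[
\sum_j|\psi(\lambda_j-z)\partial_{\lambda_j}P|\le C(1+|s|)^2/\eta^2 .
\]

Let $\Lambda$ be $1$ plus the largest of the values of $\|s\|_4$ at $z,w_1,w_2$. Let $\Upsilon\geq0$ be a number such that
\begin{equation}\label{Ups}
|\av{\cR[\bar PW]}|\le\Upsilon\Big(\|P\|_2+\frac1{N\eta}\Big)\av W .
\end{equation}
The Appendix shows that $\Upsilon=C/\eta+CN^\delta/(1+\eta)$ is admissible. Equation (\ref{loop}) with $F=\bar PW$ yields
\[
\|P\|_2^2\le C\Big(\frac\Lambda{N\eta}+\frac\Upsilon N\Big)\Big(\|P\|_2+\frac\Lambda{N\eta}\Big),
\]
and so
\begin{equation}\label{Pb}
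\|P\|_2\le C\Big(\frac\Lambda{N\eta}+\frac\Upsilon N\Big).
\end{equation}
By (\ref{stab}), $\|s-m\|_4^2\le C\|P\|_2$. Apply this at each of the three points with imaginary part at most $1$; at the others $|s|\le C$ anyway. We obtain $\Lambda^2\le C\Lambda$, that is, $\Lambda\le C$. The bound on $D$ now follows from (\ref{stab}) and (\ref{Pb}).

In the circular case $D$ is a holomorphic function of $e^{iz}$ that vanishes at $0$. Cauchy's formula on the line $\eta=1$ then gives $\|D\|_2\le CN^\delta e^{-\eta}$ for $\eta\ge2$. \hfill$\Box$

\medskip
The main step is to compare the moment with a local quantity. Put $a=-k$ and fix $\epsilon>0$. For $u$ near $E$ let
\[
w=u+i\tau\epsilon,\qquad z=u+i\eta,\qquad W=e^{aL(w)-aL(z)},\qquad f(u,\eta)=\log\av W .
\]
The quantity we want is $f(E,\infty)$. We have
\begin{equation}\label{df}
\partial_\eta f=-a\av{\Im D(z)}_W,\qquad \partial_uf=a\av{\Re D(z)-\Re D(w)}_W .
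\end{equation}

Let $\eta\ge2\tau\epsilon$, fix a small $\delta>0$, and put
\[
\cE(\eta)=\frac1{N\eta^2}+\frac{N^{-1/2+\delta}}{\eta(1+\eta)} .
\]
We use (\ref{loop}) with $F=W$, writing $N^2P=N\sigma D+D^2$. By Lemma \ref{L1}, and Cauchy's estimate for $D'$, we may drop $D^2$. In the terms $T'$ and $S$ we may also replace $T(z)$ and $T'(z)$ by $Nm$ and $Nm'$. Both $\psi(z-w)$ and $\psi(z-\bar w)$ equal $\psi(i\eta)+O(1/N\eta^2)$, so to leading order $T(w)$ enters (\ref{S}) only through its real part. Dividing by $\theta N\sigma$ gives
\begin{equation}\label{mean}
\av{D(z)}_W=A+\frac bN\av{\Re D(w)}_W+O(\cE).
\end{equation}
Here, with $m=m(z)$ and $m_0=m(u+i0)$,
\begin{align*}
\theta\sigma A&=\Big(\theta-1-\frac a2\Big)m'+a\psi(i\eta)(m-\Re m_0)-ia\psi(2i\eta)\Im m+\tfrac12A_*,\\
\theta\sigma b&=-a\psi(i\eta)+\tfrac12b_* .
\end{align*}
The terms $A_*$ and $b_*$ come from $\cR[W]$ and are calculated in (\ref{Rmean}):
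\begin{equation}\label{star}
\begin{split}
A_*&=\kappa_2\big[am\Re(m_0-m)-m^2\big]+\kappa_4\big[am^2\Re(m_0^2-m^2)-m^4\big],\\
b_*&=a\kappa_2m-a\kappa_4um^2 .
\end{split}
\end{equation}

The second term in (\ref{mean}) is not negligible, since $D(w)$ has size $N$. By (\ref{df}), however, it acts only as a translation in $u$:
\[
\partial_\eta f-\frac{\Im b}N\,\partial_uf=-a\Im A+O(\cE).
\]
In the circular case $\Im b=0$. In the other cases $\Re\sigma$ vanishes at $\eta=0$, so $\Im b$ and $\partial_u\Im b$ are $O((1+\eta)^{-2})$. In addition, $\partial_uA=O(1/\eta(1+\eta))$, and $\partial_uf=O(N)$ by Lemma \ref{L1}. Along the curve
\[
u(\eta)=E+\frac1N\int_\eta^\infty\Im b(E,\eta')\,d\eta'=E+O(1/N)
\]
we therefore have
\begin{equation}\label{char}
\frac d{d\eta}f(u(\eta),\eta)=-a\Im A(E,\eta)+O(\cE).
\end{equation}

The main term is $\Phi'(\eta)$ for an explicit function $\Phi$ that vanishes at infinity. In the circular case $\Phi=\frac{a^2}{2\beta}\log\tanh\frac\eta2$. Otherwise
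\begin{align*}
\Phi={}&\frac{a^2}{2\beta}\log\frac{\eta^2|m|^2}{1-|m|^2}-\Big(\frac{a^2}{2\beta}+\frac a\beta-\frac a2\Big)\log|1-m^2|\\
&+\frac{\kappa_2}2\big[a\Re m^2+a^2\Re m\,\Re(m-2m_0)\big]\\
&+\frac{\kappa_4}4\big[a\Re m^4+a^2\Re m^2\,\Re(m^2-2m_0^2)\big].
\end{align*}
This is checked by differentiation, using
\[
m'=-\frac m\sigma,\quad 1-m^2=-m\sigma,\quad m-\Re m_0=\frac{\sigma-i\eta}2,\quad 1-|m|^2=\frac{\eta|m|^2}{\Im m}.
\]
As $\eta\to0$ we have $m\to m_0=-e^{-i\phi}$, $|1-m^2|\to2\pi\rho$ and $\eta^2|m|^2/(1-|m|^2)\sim\pi\rho\eta$. Also
\[
\int\log|E+i\tau\epsilon-x|\rho(x)dx=\frac{E^2-2}4+\frac\epsilon N+O(N^{-2}).
\]
Now fix $R\ge2\epsilon$, put $u_N=u(R\tau)$, and integrate (\ref{char}) from $R\tau$ to $\infty$. In all three ensembles we obtain
\begin{equation}\label{red}
\log\cM_N(\epsilon)=f(u_N,R\tau)-\frac{k^2}{2\beta}\log R+O(1/R)+o(1)\qquad(N\to\infty).
\end{equation}
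The constant in $O(1/R)$ is independent of $R$.

It remains to find the limit of $f(u_N,R\tau)$. With $y=(\lambda-u_N)/\tau$, the weight at $\eta=R\tau$ is
\begin{equation}\label{locW}
W=e^{-k(R-\epsilon)+o(1)}\prod_y\Big(\frac{y^2+R^2}{y^2+\epsilon^2}\Big)^{k/2}.
\end{equation}
We use the known fact that the points $(\lambda_j-E)/\tau$ converge in law to the translation-invariant process $\mathrm{Sine}_\beta$ of intensity $1/\pi$. This is proved in \cite{VV} for the Gaussian ensemble and in \cite{KS,Na} for the circular one. For Wigner matrices, \cite[Theorem 2.2]{BEYY} gives vague convergence of all correlation functions, uniformly in the bulk, to their GOE limits, and these determine $\mathrm{Sine}_1$. (That paper normalizes the variances in each row to sum to $1$, which dilates $H$ by a factor $1+O(1/N)$.) Since $(u_N-E)/\tau$ converges, the points $y$ have the same limit.

The points with $|y|>K\geq R$ contribute at most
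\[
C_R\sum_y(y^2+K^2)^{-1}=C_R\,\tau\,\Im T(u_N+iK\tau)/K
\]
to $|\log W|$. By Lemma \ref{L1} with the trivial weight, this has mean $O(1/K)$. So (\ref{locW}) converges in law to the same functional of $\mathrm{Sine}_\beta$.

Next, $f(u,\tau\epsilon)=0$ and $\partial_\eta f=O(N)$. The same holds with $2a$ in place of $a$, so $\av{W^2}\le C_R$. Hence $\av W$ converges as well.

Let $\ell(R)$ be the logarithm of the expression under the limit sign in (\ref{F}). Then (\ref{red}) reads
\[
\limsup_{N\to\infty}|\log\cM_N(\epsilon)-\ell(R)|\le C/R .
\]
It follows that $\ell(R)$ and $\log\cM_N(\epsilon)$ converge to the same finite limit. Finally, Lemma \ref{L1} bounds $\partial_\epsilon\log\cM_N$ on compact subsets of $(0,\infty)$. The convergence is therefore locally uniform and the limit is continuous. This proves Theorem \ref{T1}.

\section*{Appendix -- The loop equation for Wigner matrices}

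Here we derive (\ref{loop}), (\ref{Ups}) and (\ref{star}). Let $G=G(z)=(H-z)^{-1}$, and let $|G|$ be its matrix absolute value. We call an event \emph{overwhelming} if, under the law weighted by $W$, its complement has probability $O(N^{-K})$ for every $K$. We write $X\prec Y$ if $|X|\le N^\delta Y$ is overwhelming for every $\delta>0$. The arbitrarily small exponent $\delta$ may change from line to line.

\medskip\noindent\emph{The resolvent under the weighted law.}
We adapt the Schur complement proof of the local semicircle law \cite{ESY}. Let $H^{(j)}$ be the $j$th minor, $G^{(j)}$ its resolvent, and $h$ the $j$th column of $H$ without its diagonal entry. The ratio of the characteristic polynomials of $H$ and $H^{(j)}$ at $w$ has modulus $|H_{jj}-w-h^TG^{(j)}(w)h|$. This lies between $\Im w$ and $|w|+|H_{jj}|+\|h\|^2/\Im w$.

Hence, conditionally on $H^{(j)}$, the weighted law of the $j$th row has density at most $N^C(1+|H_{jj}|+\|h\|)^C$ with respect to its original law. In particular each weighted moment of $\|H\|$ is at most a power of $N$.

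Under the original law, for any deterministic matrix $M$, the bounds
\[
|H_{jl}|\le N^{-1/2+\delta},\qquad |h^TMh-N^{-1}\Tr M|\le N^{-1+\delta}(\Tr M^*M)^{1/2}
\]
fail with probability $O(N^{-K})$ for every $K$ \cite[Lemma 3.1]{BEKYY}. By the density bound and Cauchy--Schwarz, they are overwhelming for $M=G^{(j)}$. Since $|\Tr G^{(j)}-T|\le C/\eta$, we get
\[
1/G_{jj}=-z-s+e_j,\qquad e_j\prec N^{-1/2}+\big((1+\Im s)/N\eta\big)^{1/2}.
\]
By a union bound over a grid, this holds simultaneously on bounded vertical segments in $\cU$.

Let $\eta\ge N^{-1+\delta}$ and suppose that $|s-m|\le\frac12$. Then $|z+s|\ge1/(2|m|)$ and $e_j=o(1)$, so $G_{jj}=-(z+s)^{-1}+O(|m|^2|e_j|)$. Averaging over $j$ gives $|P|\le C|m|\max|e_j|$. By (\ref{stab}), $|s-m|\le C|m|^2\max|e_j|=o(1)$. The supposition is true for $\eta\ge4$, and therefore by continuity for all $\eta\geq N^{-1+\delta}$.

To reach smaller $\eta$, note that $\eta\Im G$ increases with $\eta$ and that
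\begin{equation}\label{absG}
|G(z)|\le\sqrt2\int_\eta^\infty\Im G(u+i\eta')\,\frac{d\eta'}{\eta'}
\end{equation}
as quadratic forms. We conclude that throughout $\cU$
\begin{equation}\label{weak}
G_{jj}-m\prec(N\eta)^{-1/2}(1+\eta)^{-1},\qquad |G|_{jj}\prec(1+\eta)^{-1}.
\end{equation}
Moreover, for $\eta\ge N^{-1/2}$ the bound $(1+\eta)|G|_{jj}\le C\log(2+1/\eta)$ is overwhelming.

Off the overwhelming events, each estimate below remains valid with an extra factor $(N+\|H\|)^C$. These complements are therefore negligible in averages.

\medskip\noindent\emph{Cumulant expansion.}
Let $\xi$ be an entry of $H$, with cumulants $c_r$. Taylor's formula at $0$ gives the expansion (compare \cite{KKP})
\begin{equation}\label{cum}
\av{\xi\varphi(\xi)}=\sum_{r=1}^n\frac{c_{r+1}}{r!}\av{\varphi^{(r)}(\xi)}+O\Big(\Big\langle(|\xi|+N^{-1/2})^{n+2}\sup_{|t|\le|\xi|}|\varphi^{(n+1)}(t)|\Big\rangle\Big).
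\end{equation}
Apply it to each term of $F(N+zT)=F\sum_{j,l}H_{jl}G_{jl}$, with $n=3$ off the diagonal and $n=1$ on it. Write $\partial_{jl}$ for the derivative in the variable $H_{jl}=H_{lj}$. The terms that would be present for the GOE sum to
\[
\frac1N\Big(-F(T^2+T')+2\sum_j\frac{\partial_{\lambda_j}F}{\lambda_j-z}\Big).
\]
This gives (\ref{loop}) with $\cR=\cR_2+\cR_3+\cR_4+\cR_5$, where $\cR_5$ collects the remainders and
\begin{gather*}
\cR_2=\frac{\kappa_2}N\sum_j\partial_{jj}(G_{jj}F),\qquad
\cR_3=\frac{\kappa_3}{2N^{3/2}}\sum_{j\ne l}\partial_{jl}^2(G_{jl}F),\\
\cR_4=\frac{\kappa_4}{6N^2}\sum_{j\ne l}\partial_{jl}^3(G_{jl}F).
\end{gather*}

Put $X=1$ if $F=W$, and $X=|P|+1/N\eta$ if $F=\bar PW$. Let $\gamma\ge1$ be a bound for $(1+\Im z')\max_j|G(z')|_{jj}$ at the points $z'=z,w_1,w_2$. It bounds the off-diagonal entries too, and by (\ref{weak}) we can take $\gamma=N^\delta$. For $j\ne l$,
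\[
\partial_{jl}G_{jl}=-G_{jj}G_{ll}-G_{jl}^2,\qquad \partial_{jl}L(w)=2\Re G_{jl}(w),\qquad \partial_{jl}s=-\tfrac2N(G^2)_{jl},
\]
with similar formulae for $j=l$. Also $|G^2|/N\le|G|/N\eta$. It follows that $|\partial_{jl}^nP|\le C\gamma^{n+1}/N\eta$ for $n\ge1$, and that
\[
|\partial_{jl}^n(G_{jl}F)|\le C\gamma^{n+2}XW/(1+\eta).
\]
By the resolvent expansion, this bound survives a change of $H_{jl}$ by $O(N^{-1/2+\delta})$. Hence
\begin{equation}\label{R245}
|\cR_2|+|\cR_4|\le\frac{C\gamma^5XW}{1+\eta},\qquad |\av{\cR_5}|\le\frac{CN^{-1/2+\delta}\av{XW}}{1+\eta}.
\end{equation}

The term $\cR_3$ requires cancellation. For functions $M,M',M''$ of $H$,
\begin{multline}\label{tri}
\Big|\sum_{j,l}M_{jl}M'_{jl}M''_{jl}\Big|+\Big|\sum_{j,l}M_{jl}M'_{jj}M''_{ll}\Big|\\
\le2N\|M\|\max_j|M'|_{jj}\max_j|M''|_{jj}.
\end{multline}
For the second sum this is immediate. For the first, expand $M'$ and $M''$ in the real eigenvectors $v_\alpha$ of $H$. Then bound the quadratic form of $M$ on the vector $(v_\alpha(j)v_{\alpha'}(j))_j$ by $\|M\|\sum_jv_\alpha(j)^2v_{\alpha'}(j)^2$.

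Each term of $\partial_{jl}^2(G_{jl}F)$ is a scalar times a product of one of the two shapes in (\ref{tri}). With one exception we can take $M=G(z)$ or $M=\overline{G(z)^2}/N$. Since $\|G(z)\|\le1/\eta$, these terms contribute $\prec N^{-1/2}XW/\eta$ to $\cR_3$. So do the terms with $j=l$ that complete the sums.

The exception is the term containing $G_{jj}G_{ll}\,\partial_{jl}W$. Its contribution is at most $CN^{-3/2}XW\max_{w=w_1,w_2}d^*|G(w)|d$, where $d=(G_{jj}(z))_j$. Let $\mathbf 1$ be the vector of ones. We have $\|G(w)\|\le CN$, and $\|d-m\mathbf 1\|^2\prec1/\eta$ by (\ref{weak}). Therefore
\begin{equation}\label{exc}
d^*|G(w)|d\prec|m|^2\,\mathbf 1^T|G(w)|\mathbf 1+N/\eta .
\end{equation}

\medskip\noindent\emph{Proof of (\ref{Ups}).}
First let $w_1=w_2=z$. Then (\ref{exc}) is $\prec N/\eta$. We may also take $\gamma=C\log(2+1/\eta)$ for $\eta\ge N^{-1/2}$, and $\gamma=N^\delta$ otherwise. By (\ref{R245}), $\Upsilon=C/\eta$ is admissible for these weights. The proof of Lemma \ref{L1} then gives $\|D(z)\|_2\le C/\eta(1+\eta)$ for $W=e^{aL(z)}$. Integrating $\partial_\eta\log\av{e^{aL(z)}}=a\av{\Im D}_W$ from infinity, we find
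\[
|\log\av{e^{aL(z)}}|\le C\log N\qquad(z\in\cU)
\]
for every fixed real $a$.

For a general weight, Cauchy--Schwarz now gives $\av{W^2}\le N^C$ and $\av W\ge\av{W^{-1}}^{-1}\ge N^{-C}$. Hence any event that is overwhelming for the original law is overwhelming for the weighted law.

This lets us use the isotropic local law \cite[Theorem 2.12]{BEKYY}, with the same harmless dilation as before. It implies that, with overwhelming probability under the original law, $|\mathbf 1^TG(z)\mathbf 1|\le CN$ for all $|u|\le3$ and $N^{-1+\delta}\le\eta\le1$. By (\ref{absG}) and monotonicity, $\mathbf 1^T|G(w)|\mathbf 1\prec N$ on $\cU$. So (\ref{exc}) is $\prec N/\eta$ for all weights, and
\begin{equation}\label{R3}
\cR_3\prec N^{-1/2}XW/\eta .
\end{equation}
Together with (\ref{R245}), this proves (\ref{Ups}) with $\Upsilon=C/\eta+CN^\delta/(1+\eta)$.

\medskip\noindent\emph{Proof of (\ref{star}).}
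Let $F=W=e^{aL(w)-aL(z)}$ as in Section \ref{s3}. We write $\simeq$ for equality of averages up to $O(N^{-1/2+\delta}\av W/\eta)$. By (\ref{R245}) and (\ref{R3}), $\cR_3\simeq\cR_5\simeq0$. By (\ref{weak}) we may replace $G_{jj}(z)$ and $s(z)$ by $m$, so
\[
\cR_2\simeq\kappa_2W\big[am\Re(s(w)-m)-m^2\big].
\]
In $\cR_4$, any term with an off-diagonal factor $G_{jl}(z)$ is negligible, because
\[
N^{-2}\sum_{j,l}|G_{jl}|\le(\Im s/N\eta)^{1/2}\prec N^{-1/2}/\eta .
\]
Apart from such terms, $\partial_{jl}G_{jl}=-G_{jj}G_{ll}$ and $\partial_{jl}^3G_{jl}=-6G_{jj}^2G_{ll}^2$, while the derivatives of even order vanish. Thus
\[
\cR_4\simeq-\kappa_4\Big[m^4W+\frac{m^2}{2N^2}\sum_{j\ne l}\partial_{jl}^2W\Big].
\]
Now use (\ref{cum}) in the opposite direction, with $n=1$ and $\varphi=\partial_{jl}W$. Together with $\Tr HG(z')=N+z'T(z')$, it gives
\[
\frac{m^2}{N^2}\sum_{j\ne l}\partial_{jl}^2W\simeq\frac{m^2}N\sum_{j\ne l}H_{jl}\partial_{jl}W\simeq2am^2W\,\Re\big(ws(w)-zm\big).
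\]
Finally, $zm=-1-m^2$, $um_0=-1-m_0^2$ and $w=u+O(1/N)$. Substituting $s(w)=m(w)+D(w)/N$, we arrive at
\begin{equation}\label{Rmean}
\frac{\av{\cR[W]}}{\av W}=A_*+\frac{b_*}N\av{\Re D(w)}_W+O\Big(\frac{N^{-1/2+\delta}}\eta\Big),
\end{equation}
with $A_*$ and $b_*$ as in (\ref{star}). After division by $\sigma$ the error is $O(\cE)$, as required in (\ref{mean}).

\end{document}
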